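\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definitionalph}{Definition}
\renewcommand{\thedefinitionalph}{\Alph{definitionalph}}
\newcommand{\R}{\mathbb R}
\newcommand{\rn}{\mathbb R^n}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\supp}{supp}

\title[Sharp trace inequalities under co-canceling constraints]
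{Sharp trace inequalities for Riesz potentials under co-canceling constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B35, 46E30, 46E35, 28A78}
\keywords{Riesz potentials; co-canceling operators; trace inequalities;
rearrangement-invariant spaces; Hausdorff dimension}

\begin{document}

\begin{abstract}
Breit, Cianchi and Spector showed that a one-dimensional Hardy inequality
implies a Riesz potential inequality, in rearrangement-invariant norms, for
fields obeying a co-canceling constraint. We prove the converse, and we extend
the equivalence to trace inequalities with respect to Frostman measures of
dimension $d\in[n-\alpha,n]$, where $\alpha$ is the order of the potential.
The Hardy inequality is sufficient unless $d=n-\alpha\ge\kappa$, where $\kappa$
is the least dimension of a flat measure obeying the constraint. In the
remaining case a logarithmic condition replaces it, and this condition is also
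necessary for operators of constant rank. The proof shows that every measure
solving a linear constant coefficient system has Hausdorff dimension at least
$\kappa$, as conjectured by Rai\c{t}\u{a} and by Arroyo-Rabasa, De Philippis,
Hirsch and Rindler.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $\alpha\in(0,n)$, and let $I_\alpha$ be the Riesz potential in $\rn$, that
is, the Fourier multiplier with symbol $|\xi|^{-\alpha}$. It does not map
$L^1$ into $L^{\frac n{n-\alpha}}$. After the work of Bourgain and Brezis
\cite{BB}, Van Schaftingen \cite{VS} found that this bound is recovered for
fields $F:\rn\to\R^m$ such that
\begin{equation}\label{constr}
\cL F=0,
\end{equation}
where $\cL$ is a homogeneous co-canceling differential operator. The target was
reduced to the Lorentz space $L^{\frac n{n-\alpha},1}$ in \cite{HS,HRS,St1}.
Breit, Cianchi and Spector \cite[Theorem 3.1]{BCS} then reached arbitrary
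rearrangement-invariant spaces $X$ and $Y$. They proved that, under
\eqref{constr}, the inequality $\|I_\alpha F\|_{Y(\rn)}\le c\|F\|_{X(\rn)}$
follows from the case $d=n$ of the Hardy inequality
\begin{equation}\label{hardy}
\bigg\|\int_{s^{n/d}}^\infty r^{-1+\frac\alpha n}f(r)\,dr\bigg\|_{Y(0,\infty)}
\le c_1\|f\|_{X(0,\infty)}.
\end{equation}

Our concern is the more general trace inequality
\begin{equation}\label{trace}
\|I_\alpha F\|_{Y(\rn,\mu)}\le c_2\|F\|_{X(\rn)},
\end{equation}
where $d\in[n-\alpha,n]$ and $\mu$ belongs to the class $\cF_d$ of Borel
measures such that $\mu(B_r(x))\le r^d$ for every ball. For Sobolev functions,
the link between trace inequalities and \eqref{hardy} was established in
\cite{CPS}. Under \eqref{constr}, Stolyarov \cite{St1} obtained \eqref{trace}
with $X=L^1$ and $Y=L^{\frac d{n-\alpha}}$ when $d>n-\alpha$; see also
\cite{GRV}. The strongest member of this family is the limiting one:
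\begin{equation}\label{L1}
\int_{\rn}|I_\alpha F|\,d\mu\le c\|F\|_{L^1(\rn)}
\qquad\text{for $\mu\in\cF_{n-\alpha}$.}
\end{equation}
Here different co-canceling operators behave differently. Rai\c{t}\u{a},
Spector and Stolyarov \cite{RSS} showed that \eqref{L1} holds for
divergence-free fields exactly when $n-\alpha<1$, and deduced it in that range
for all first-order co-canceling operators. They observed that for curl-free
fields the range is $n-\alpha<n-1$. They also asked whether \eqref{L1} always
holds when $n-\alpha$ is below the least Hausdorff dimension of a measure
obeying the constraint \cite[Open Question 1.1]{RSS}. Martingale models of this
question are treated in \cite{ASW,St3}.

Finding that least dimension is itself a well-known problem, which goes back to
\cite{RW}. The natural candidate is the least integer $\kappa$ such that some
measure $a\,\cH^\kappa\llcorner\pi$, with $a\ne0$ and $\pi$ a $\kappa$-plane,
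satisfies \eqref{constr}. That $\kappa$ is the answer was conjectured by
Rai\c{t}\u{a} and by Arroyo-Rabasa, De Philippis, Hirsch and Rindler; see
\cite[Conjecture 1.6]{ADHR}. It is known for first-order systems and for scalar
second-order operators \cite{ADHR,AR1}. Further lower bounds are given in
\cite{Ay,St2}, and a sharp one for complex-elliptic operators in \cite{AR2}.

We prove that the same integer governs both problems:
\begin{verse}
\emph{``The Hardy inequality \eqref{hardy} implies the constrained trace
inequality \eqref{trace}, except when $d=n-\alpha\ge\kappa$.''}
\end{verse}
This is Theorem \ref{thmA}, which also contains the converse implication. Its
case $d=n$ turns the theorem of \cite{BCS} into a characterization. For
operators of constant rank the exception is genuine, and Theorem \ref{thmB}
gives the necessary and sufficient condition that applies there. For these
operators \eqref{trace} is thus characterized for all $X$, $Y$, $\alpha$ and
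$d\in[n-\alpha,n]$. In particular, \eqref{L1} holds if and only if
$n-\alpha<\kappa$, which answers the question of \cite{RSS} for such
constraints. An interior version of \eqref{L1} has the same threshold with no
rank assumption. Finally, Theorem \ref{dimension} proves the dimension
conjecture for every operator with constant coefficients.

For example, one has $\kappa=2$ for the operator
$\partial_1^3+\partial_2^3+\partial_3^3$ in $\R^3$. The measures that it
annihilates therefore have dimension at least $2$, whereas the bound of
\cite{ADHR} is $1$.

The argument of \cite{BCS,BCS2} reduces every constraint to a higher-order
divergence. That operator has $\kappa=1$, so the reduction loses the threshold.
Our main new tool is an $L^2$ estimate for nonnegative solutions, proved in
Section \ref{positive} by induction on the dimension. Their energy travels along
lines, and by positivity one can average along these lines and remove one
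variable. In Section \ref{estimate} this estimate is transferred to vector
fields. There we follow \cite{ASW,St1} in distinguishing the cubes where the
field has a nearly constant direction from those where the triangle inequality
has a definite defect, and in summing the defects telescopically.

\section{Function-space background}\label{back}

We write $\lesssim$ for an inequality up to a constant that depends only on the
dimensions, the operators and the exponents involved, and $\approx$ for two such
inequalities. Balls $B_r(x)$ are open, and $B_r=B_r(0)$. The half-open dyadic
cubes of side $2^{-j}$ form the family $\cD_j$, and $\cD_j(Q)$ consists of those
contained in $Q$. By $\lambda Q$ we mean the open cube concentric with $Q$ and
$\lambda$ times as large.

The decreasing rearrangement of $|u|$ with respect to a measure $\mu$ is denoted
by $u^*_\mu$, or by $u^*$ if the measure is clear, and
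$u^{**}(s)=\frac1s\int_0^su^*$. Rearrangement-invariant function norms
$\|\cdot\|_{X(0,\infty)}$ and their associate norms $\|\cdot\|_{X'(0,\infty)}$
are understood as in \cite[Chapters 1 and 2]{BS}. We set
$\|u\|_{X(\rn,\mu)}=\|u^*_\mu\|_{X(0,\infty)}$, and omit $\mu$ when it is the
Lebesgue measure. Measures in $\cF_d$ have no atoms, so that
\begin{equation}\label{dual}
\|u\|_{Y(\rn,\mu)}=\sup\bigg\{\int|u|g\,d\mu:\ g\ge0,\
\|g\|_{Y'(\rn,\mu)}\le1\bigg\}.
\end{equation}
We use the following facts from \cite{BS}. If $u^{**}\le v^{**}$, then
$\|u\|_X\le\|v\|_X$. Dilations are bounded in $X(0,\infty)$, and so is averaging
over the members of a partition. The Hardy--Littlewood maximal function
satisfies $(MF)^*\lesssim F^{**}$.

Assume that
\begin{equation}\label{int}
\int_0^\infty F^*(r)\min\{1,r^{-1+\frac\alpha n}\}\,dr<\infty.
\end{equation}
Then $I_\alpha|F|$ is locally integrable. Since $\mu$ may be singular, we agree
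that
\[
|I_\alpha F|(x)=\limsup_{r\to0}\bigg|\fint_{B_r(x)}I_\alpha F\,dy\bigg|
\qquad\text{for every $x\in\rn$.}
\]
This is the usual value wherever $I_\alpha|F|(x)<\infty$.

Given a function $g$, either on $(0,\infty)$ or on $(\rn,\mu)$, we put
\begin{equation}\label{h}
h_g(r)=r^{-1+\frac\alpha n}\int_0^{r^{d/n}}g^*(s)\,ds\qquad\text{for $r>0$.}
\end{equation}
By duality and Fubini's theorem, \eqref{hardy} is equivalent to
\begin{equation}\label{hardydual}
\|h_g\|_{X'(0,\infty)}\le c_1\|g\|_{Y'(0,\infty)}\qquad\text{for every $g$.}
\end{equation}
If $d=n-\alpha$, then $h_g(r)=g^{**}(r^{d/n})$.

\section{Main results}\label{main}

Let $n\ge2$, and let $\cL=\sum_{|\mathbf i|=k}L_{\mathbf i}\partial^{\mathbf i}$,
where $k\ge1$ and the maps $L_{\mathbf i}:\R^m\to\R^l$ are linear. Its symbol is
$\cL(\xi)=\sum\xi^{\mathbf i}L_{\mathbf i}$. The operator has \emph{constant
rank} if the rank of $\cL(\xi)$ is the same for all $\xi\ne0$. We denote by
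$X_\cL$ the set of fields in $X(\rn)$ that satisfy \eqref{constr} in the sense
of distributions.

\begin{definitionalph}[{\bf Flat dimension}]
We set
\[
\kappa=\kappa(\cL)=n-\max\Big\{\dim V:\ V\text{ is a subspace of }\rn,\
\bigcap_{\xi\in V}\ker\cL(\xi)\ne\{0\}\Big\}.
\]
The operator $\cL$ is \emph{co-canceling} if $\kappa\ge1$.
\end{definitionalph}

The measure $a\,\cH^j\llcorner V^\perp$, with $j=n-\dim V$, is annihilated by
$\cL$ if and only if $\cL(\xi)a=0$ for all $\xi\in V$. Hence $\kappa$ is the
integer described in Section \ref{intro}; it is called $\ell^*$ in \cite{ADHR}.
For instance, $\kappa(\operatorname{div})=1$ and
$\kappa(\operatorname{curl})=n-1$.

Let $\cL$ be co-canceling, $\alpha\in(0,n)$ and $d\in[n-\alpha,n]$. Exactly one
of the following conditions holds:
\begin{gather}
d>n-\alpha\quad\text{or}\quad d=n-\alpha<\kappa;\tag{A}\label{A}\\
d=n-\alpha\ge\kappa.\tag{B}\label{B}
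\end{gather}
In the next two theorems, $\|\cdot\|_{X(0,\infty)}$ and $\|\cdot\|_{Y(0,\infty)}$
are arbitrary rearrangement-invariant function norms.

\begin{theorem}[{\bf Reduction to the Hardy inequality}]\label{thmA}
Let $\cL$ be co-canceling.

{\rm(i)} Assume \eqref{A}. If \eqref{hardy} holds for every $f\in X(0,\infty)$,
then every $F\in X_\cL$ satisfies \eqref{int}, and \eqref{trace} holds for every
$F\in X_\cL$ and $\mu\in\cF_d$, with $c_2=c(\cL,\alpha,d)\,c_1$.

{\rm(ii)} Assume that $\ker\cL(\xi)\ne\{0\}$ for every $\xi$. If \eqref{trace}
holds with $d\mu=|x|^{d-n}dx$ for every $F\in C_c^\infty(\rn,\R^m)$ satisfying
\eqref{constr}, then \eqref{hardy} holds with some constant $c_1$.
\end{theorem}

The measure in (ii) is a multiple of an element of $\cF_d$, and it is the
Lebesgue measure if $d=n$. When the assumption of (ii) on $\cL$ fails,
$\cL(\xi)$ is injective for a.e.\ $\xi$, and no nonzero integrable field
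satisfies \eqref{constr}.

\begin{theorem}[{\bf The logarithmic case}]\label{thmB}
Let $\cL$ be co-canceling, and assume \eqref{B}. If
\begin{equation}\label{log}
\Big\|\sup_{t\ge r}\,g^{**}(t^{d/n})\log\frac{et}r\Big\|_{X'(0,\infty)}
\le c_1\|g\|_{Y'(0,\infty)}\qquad\text{for every $g$,}
\end{equation}
then the conclusion of Theorem \ref{thmA}{\rm(i)} holds. Conversely, if $\cL$
has constant rank and \eqref{trace} holds for every $\mu\in\cF_d$ and every
$F\in C^\infty_c(\rn,\R^m)$ satisfying \eqref{constr}, then \eqref{log} holds
with some constant $c_1$.
\end{theorem}

\begin{corollary}[{\bf The limiting $L^1$ inequality}]\label{corL1}
Let $\cL$ be co-canceling, and consider the following assertions.

{\rm(i)} $n-\alpha<\kappa$.

{\rm(ii)} There is a constant $c$ such that
$\int_{B_1}|I_\alpha F|\,d\mu\le c\|F\|_{L^1(\rn)}$ for every
$\mu\in\cF_{n-\alpha}$ and every $F\in L^1(\rn)$ with $\cL F=0$ in $B_2$.

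{\rm(iii)} There is a constant $c$ such that \eqref{L1} holds for every
$F\in L^1_\cL$.

\noindent
Then {\rm(i)} and {\rm(ii)} are equivalent, and they imply {\rm(iii)}. If $\cL$
has constant rank, all three are equivalent.
\end{corollary}

\begin{theorem}[{\bf Dimension of constrained measures}]\label{dimension}
Let $\cA$ be a linear differential operator with constant coefficients and
principal part $\cL$. Let $G$ be an $\R^m$-valued Radon measure on an open set
$\Omega\subset\rn$, such that $\cA G=0$. Then $|G|(Z)=0$ for every Borel set
$Z\subset\Omega$ of Hausdorff dimension less than $\kappa(\cL)$.
\end{theorem}

When $\cA=\cL$, flat measures show that this bound is attained.

\begin{remark}
The rank assumption cannot be dropped from the converse statements. In $\R^3$,
the operator $\cL=\partial_1\operatorname{curl}$ has $\kappa=1$, yet
$L^1_\cL=L^1_{\operatorname{curl}}$, so that \eqref{L1} holds for $n-\alpha<2$.
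We do not determine the exact range of \eqref{L1} for operators of nonconstant
rank. Nor do we decide whether $|G|\ll\cH^\kappa$ in Theorem \ref{dimension}, a
stronger form of the conjecture that is also stated in \cite{ADHR}.
\end{remark}

\begin{example}
Assume \eqref{A}, and let $p=\frac d{n-\alpha}$ and $\varrho\ge0$. The function
$g(s)=s^{\frac1p-1}\log^\varrho(e+\frac1s)$ has
$h_g(r)\approx\log^\varrho(e+\frac1r)$. Theorem \ref{thmA} gives, under
\eqref{constr} and for $\mu\in\cF_d$,
\[
\int_0^\infty(I_\alpha F)^*_\mu(s)\,s^{\frac1p-1}\log^\varrho(e+\tfrac1s)\,ds
\lesssim\int_0^\infty F^*(r)\log^\varrho(e+\tfrac1r)\,dr.
\]
Thus $I_\alpha$ maps $L(\log L)^\varrho_\cL$ into the Lorentz--Zygmund space
$L^{p,1,\varrho}(\mu)$. If $d=n-\alpha<\kappa$, the target is
$L(\log L)^\varrho(\mu)$, with no loss in the logarithm.
\end{example}

\begin{example}
The constraint still helps under \eqref{B}. Since
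$\log\frac{et}r\lesssim\log(e+t)\log(e+\frac1r)$ for $t\ge r$, Theorem
\ref{thmB} gives
\[
\int_0^\infty\frac{(I_\alpha F)^*_\mu(s)}{\log(e+s)}\,ds
\lesssim\int_0^\infty F^*(r)\log(e+\tfrac1r)\,dr.
\]
Without \eqref{constr} this is false. For a nonnegative bump $F$ and
$d\mu=|x|^{d-n}dx$, one has $(I_\alpha F)^*_\mu(s)\approx1/s$ for large $s$.
\end{example}

\section{An estimate for nonnegative solutions}\label{positive}

For a nonnegative measure $\sigma$ on $\R^N$, put
$\sigma_r(x)=r^{-N}\sigma(B_r(x))$.

\begin{theorem}[{\bf $L^2$ estimate}]\label{L2}
Let $\beta<\kappa(\cL)$. There is a constant $c$ such that
\[
\int_{B_1}\sigma_r^2\,dx\le c\,r^{\beta-n}\sigma(B_3)^2
\qquad\text{for $0<r\le1$,}
\]
whenever $\sigma$ is a finite nonnegative measure on $\rn$, $a$ is a unit vector
in $\R^m$, and $\cL(a\sigma)=0$ in $B_3$.
\end{theorem}

Let $\cP$ be a compact set of homogeneous polynomial maps $\R^N\to\R^l$ of degree
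$k$, possibly containing $0$. A \emph{$\cP$-solution in $\Omega$} is a finite
nonnegative measure $\sigma$ on $\R^N$ such that $P(\nabla)\sigma=0$ in $\Omega$
for some $P\in\cP$. We call $\gamma\ge0$ \emph{admissible} for $\cP$ if there is
a constant $c$ such that
\begin{equation}\label{adm}
\int_{B_R(x)}\sigma_r^2\,dy\le c\,(R/r)^\gamma R^{-N}\sigma(B_{3R}(x))^2
\end{equation}
for $0<r\le R$ and for every $\cP$-solution in $B_{3R}(x)$. Let $\gamma(\cP)$ be
the infimum of the admissible exponents. Plainly $\gamma(\cP)\le N$. For
$N\ge2$, let $\cP'$ be the compact set of all maps $P\circ O$, where $P\in\cP$
and $O:\R^{N-1}\to\R^N$ is a linear isometry.

The first lemma concerns superpositions of segments that are dominated by the
square of a solution.

\begin{lemma}\label{tubes}
Let $N\ge2$, $\gamma'>\gamma(\cP')$ and $0<s\le L\le R$. Let $\sigma$ be a
$\cP$-solution in $B_{5R}$. Let $\Pi$ be a finite nonnegative measure on
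$B_R\times\mathbb S^{N-1}$, and let $\nu^t$ be its image under
$(x,\omega)\mapsto x+t\omega$. Assume that
\[
\nu^t(B_s(x))\le s^{-N}\sigma(B_{10s}(x))^2\qquad\text{for $x\in\R^N$ and
$|t|\le L$.}
\]
Then the total mass of $\Pi$ is at most
$c(\cP,\gamma')(L/s)^{\gamma'}\int_{B_{3R}}\sigma_{10L}^2\,dx$.
\end{lemma}

\begin{proof}
Fix $\gamma''\in(\gamma(\cP'),\gamma')$, and let $c_0$ be the constant in
\eqref{adm} for $\cP'$ and $\gamma''$.

\emph{Step 1.} For every $\rho\in(0,1]$ there is $T\ge5$ with the following
property. Let $\lambda>0$ and $|\omega|=1$, let $\tau$ be a $\cP$-solution in
$B_{2T\lambda}(x)$, and let $\bar\tau$ be the average of the translates
$\tau(\cdot+t\omega)$ over $|t|\le T\lambda$. Then
\begin{equation}\label{avg}
\int_{B_\lambda(x)}\inf_{|t|\le T\lambda}\tau_{\rho\lambda}(y+t\omega)^2\,dy
\le c_0\rho^{-\gamma''}\lambda^{-N}\bar\tau(B_{5\lambda}(x))^2.
\end{equation}
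We may take $x=0$ and $\lambda=1$. Suppose that \eqref{avg} fails for $T_i$,
$\omega_i$, $\tau^i$, with $T_i\to\infty$ and $\bar\tau^i(B_5)=1$. Put
\[
\eta^i=\frac1{T_i}\int_{-T_i}^{T_i}\Big(1-\frac{|t|}{T_i}\Big)
\tau^i(\cdot+t\omega_i)\,dt.
\]
This is a $\cP$-solution in $B_5$, with $\eta^i(B_5)\le2$ and
$|\partial_{\omega_i}\eta^i|(B_5)\le2/T_i$. The infimum in \eqref{avg} is at most
$\eta^i_\rho(y)^2$. Along a subsequence, $\omega_i\to\omega$, and $\eta^i$
converges weakly$^*$ in $B_5$ to a $\cP$-solution $\eta$ with
$\partial_\omega\eta=0$. On the cylinder $B'_3\times(-3,3)$ with axis $\omega$ we
thus have $\eta=\eta'\otimes dt$, where $\eta'$ is a $\cP'$-solution in $B_3'$
and $\eta'(B_3')\le\frac13$. Moreover, $\eta^i_\rho\to\eta_\rho$ boundedly a.e.\
in $B_1$, and $\eta_\rho(y)\le2\eta'_\rho(y')$ there. Hence
\[
c_0\rho^{-\gamma''}\le\int_{B_1}\eta_\rho^2\,dy
\le8\int_{B_1'}(\eta'_\rho)^2\,dy'\le\tfrac89c_0\rho^{-\gamma''},
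\]
a contradiction.

\emph{Step 2.} Let $K\ge5$ be a large constant, chosen below, and let $T$
correspond to $\rho=5/K$. After splitting $\Pi$ into a bounded number of parts,
we may assume that all its directions lie within $1/(4TK)$ of one unit vector
$\omega$. Put $s_i=K^is$. Let $I$ be the largest positive integer with
$8Ts_I\le L$, or $I=0$ if there is none. Put $L_i=2T(s_1+\dots+s_i)$, so that
$L_i\le L/2$ for $i\le I$. Let $\sigma^0=\sigma$, and let $\sigma^i$ be the
average of $\sigma^{i-1}(\cdot+t\omega)$ over $|t|\le2Ts_i$. For $i\le I$, these
are $\cP$-solutions in $B_{4R}$. We claim that, for $0\le i\le I$,
\begin{equation}\label{ind}
\nu^t(B_{s_i}(x))\le K^{i\gamma'}s_i^{-N}\sigma^i(B_{10s_i}(x))^2
\qquad\text{for $x\in\R^N$, $|t|\le L-L_i$.}
\end{equation}
The case $i=0$ is the hypothesis. Assume \eqref{ind} for some $i<I$, and let
$|t|\le L-L_{i+1}$. If $|t'|\le2Ts_{i+1}$, the restriction on the directions
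gives
\[
\nu^t(B_{s_i/2}(y))\le\nu^{t+t'}(B_{s_i}(y+t'\omega))
\le10^{2N}K^{i\gamma'}s_i^N\,\sigma^i_{10s_i}(y+t'\omega)^2.
\]
We may assume that $|x|<3R$, since otherwise $\nu^t(B_{s_{i+1}}(x))=0$. Take the
infimum in $t'$, integrate over $y\in B_{2s_{i+1}}(x)$, and apply \eqref{avg}
with $\lambda=2s_{i+1}$. This yields
\[
\nu^t(B_{s_{i+1}}(x))\le CK^{\gamma''}K^{i\gamma'}s_{i+1}^{-N}
\sigma^{i+1}(B_{10s_{i+1}}(x))^2,
\]
with $C$ independent of $K$. Choosing $K$ so that $CK^{\gamma''}\le K^{\gamma'}$
proves \eqref{ind}.

Now integrate \eqref{ind}, with $i=I$ and $t=0$, over $x\in B_{2R}$. By Jensen's
inequality,
\[
\nu^0(\R^N)\lesssim K^{I\gamma'}\int_{B_{2R}}(\sigma^I_{10s_I})^2\,dx
\le K^{I\gamma'}\int_{B_{3R}}\sigma_{10s_I}^2\,dx.
\]
Since $s_I\le L\lesssim s_I$, the conclusion follows.
\end{proof}

The next lemma produces the segments. It rests on the classical fact that energy
propagates along bicharacteristics, which we express through a wave packet
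transform in the spirit of \cite{CF}.

\begin{lemma}\label{drop}
If $N\ge2$ and $0\notin\cP$, then $\gamma(\cP)\le\gamma(\cP')$.
\end{lemma}

\begin{proof}
Suppose that $\gamma(\cP')<\gamma'<\gamma(\cP)$, and put
$b=\frac1{16}\min\{1,\gamma(\cP)-\gamma'\}$. We show that, if $\gamma$ is
admissible for $\cP$, then \eqref{adm} also holds with the exponent
$\gamma-2b^k$. For $\gamma$ close to $\gamma(\cP)$ this is a contradiction.

By scaling and covering, it suffices to prove that
\begin{equation}\label{goal}
\int_{B_R}\sigma_1^2\,dx\lesssim R^{-2b^k}
\end{equation}
when $R$ is large, $P(\nabla)\sigma=0$ in $B_{27R}$ for some $P\in\cP$, and
$R^{\gamma-N}\sigma(B_{27R})^2=1$. By \eqref{adm},
\begin{equation}\label{apriori}
\int_{B_{9R}}\sigma_r^2\,dx\lesssim r^{-\gamma}\qquad\text{for $0<r\le9R$.}
\end{equation}
Fix $\phi\in C_c^\infty(B_2)$ with $\chi_{B_1}\le\phi\le1$, and put
$f=\phi(\cdot/R)\,(\sigma*\phi)$. Write $D=-i\nabla$. From \eqref{apriori} and
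the Leibniz rule,
\begin{equation}\label{start}
\|f\|_{W^{2k,2}}\lesssim1\qquad\text{and}\qquad\|P(D)f\|_2\lesssim R^{-1}.
\end{equation}
We claim that, for a real polynomial $q$ of degree at most $k$ with bounded
coefficients, and for $\varepsilon\in[1/R,1]$,
\begin{equation}\label{claim}
\|q(D)f\|_2\lesssim\varepsilon\qquad\text{implies}\qquad
\|(\nabla q)(D)f\|_2\lesssim\varepsilon^b.
\end{equation}
Starting from \eqref{start}, apply \eqref{claim} to the components of $P$ and
then to their successive derivatives. After $k$ steps we obtain
$|\nabla^kP|\,\|f\|_2\lesssim R^{-b^k}$. The constant $|\nabla^kP|$ is bounded
away from zero on $\cP$, and $f\ge\sigma_1$ in $B_R$. Hence \eqref{goal} follows.

To prove \eqref{claim}, put $s=\varepsilon^{-1/2}$, $L=\varepsilon^{-3/4}$ and
$\tau=\varepsilon^{1/8}$. Fix a real $\varphi\in C_c^\infty(B_1)$ with
$\|\varphi\|_2=1$, let $\varphi^s=s^{-N/2}\varphi(\cdot/s)$, and define
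\[
U(x,\xi)=(2\pi)^{-N/2}\int f(x-y)\varphi^s(y)e^{iy\cdot\xi}\,dy.
\]
Then $\int|U(x,\xi)|^2d\xi=(f^2*(\varphi^s)^2)(x)$. The unitary Fourier transform
of $U$ in $x$ is $\widehat f(\eta)\widehat{\varphi^s}(\eta-\xi)$. Below,
unlabeled norms are those of $L^2(dx\,d\xi)$. Since $q$ is real,
\[
\big|\nabla q(\xi)\cdot\nabla_x|U|\big|
\le\big|\nabla q(\xi)\cdot(D_x-\xi)U+q(\xi)U\big|\quad\text{a.e.}
\]
The operator on the right has the symbol
\[
q(\xi)+\nabla q(\xi)\cdot(\eta-\xi)
=q(\eta)+O\big(|\eta-\xi|^2(1+|\eta|+|\eta-\xi|)^k\big).
\]
Plancherel's theorem and \eqref{start} therefore give
\begin{equation}\label{transport}
\big\|\nabla q(\xi)\cdot\nabla_x|U|\big\|\lesssim\|q(D)f\|_2+s^{-2}
\lesssim\varepsilon.
\end{equation}
In the same way,
\begin{equation}\label{symbol}
\|(\nabla q)(D)f\|_2\lesssim\|\nabla q(\xi)U\|+s^{-1},\qquad
\big\||\nabla q(\xi)|^2U\big\|\lesssim1.
\end{equation}

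Let $\Xi=\{\xi:|\nabla q(\xi)|\ge\tau\}$. For $\xi\in\Xi$ put
\[
\omega_\xi=\frac{\nabla q(\xi)}{|\nabla q(\xi)|},\qquad
H(x,\xi)=\inf_{|t|\le L}|U(x+t\omega_\xi,\xi)|.
\]
Integrating along segments and using \eqref{transport}, we get
\begin{equation}\label{near}
\big\||U|-H\big\|_{L^2(\R^N\times\Xi)}\lesssim L\varepsilon/\tau
=\varepsilon^{1/8}.
\end{equation}
Let $\Pi$ be the image of the measure $H^2dx\,d\xi$ on $\R^N\times\Xi$ under
$(x,\xi)\mapsto(x,\omega_\xi)$. It is carried by $B_{3R}\times\mathbb S^{N-1}$.
For $|t|\le L$, the corresponding measure $\nu^t$ has density
\[
\int_\Xi H(y-t\omega_\xi,\xi)^2d\xi\le\int|U(y,\xi)|^2d\xi
=(f^2*(\varphi^s)^2)(y).
\]
Now $f\le2^N\sigma_2\chi_{B_{2R}}$. Thus \eqref{adm}, applied in $B_{2s}(x)$ when
this ball meets $B_{2R}$, gives
\[
\nu^t(B_s(x))\le\int_{B_{2s}(x)}f^2\,dy
\lesssim s^\gamma s^{-N}\sigma(B_{10s}(x))^2\qquad\text{for all $x$.}
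\]
By Lemma \ref{tubes}, with $3R$ in place of $R$, and by \eqref{apriori},
\[
\|H\|^2_{L^2(\R^N\times\Xi)}\lesssim s^\gamma(L/s)^{\gamma'}L^{-\gamma}
=\varepsilon^{(\gamma-\gamma')/4}\le\varepsilon^{4b}.
\]
Together with \eqref{near}, this shows that
$\|U\|_{L^2(\R^N\times\Xi)}\lesssim\varepsilon^{2b}$. Consequently,
\[
\|\nabla q(\xi)U\|^2\le\tau^2\|U\|^2
+\|U\|_{L^2(\R^N\times\Xi)}\big\||\nabla q(\xi)|^2U\big\|
\lesssim\varepsilon^{2b},
\]
and \eqref{claim} follows from \eqref{symbol}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{L2}]
For $1\le N\le n$, let $\cP_N$ be the set of maps $\xi\mapsto\cL(O\xi)a$, where
$|a|=1$ and $O:\R^N\to\rn$ is a linear isometry. Then $\cP_N'=\cP_{N-1}$, and
$0\notin\cP_N$ for $N>n-\kappa$. If $\kappa<n$, Lemma \ref{drop} gives
$\gamma(\cP_n)\le\gamma(\cP_{n-\kappa})\le n-\kappa$. If $\kappa=n$, it gives
$\gamma(\cP_n)\le\gamma(\cP_1)=0$, because $\cP_1$-solutions are then polynomials
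of degree less than $k$. In either case $n-\beta$ is admissible for $\cP_n$.
\end{proof}

\section{A rearrangement estimate}\label{estimate}

With $h_g$ as in \eqref{h}, define the nonincreasing function
\[
\cR g(r)=\begin{cases}\sup_{t\ge r}h_g(t)&\text{under \eqref{A},}\\[2pt]
\sup_{t\ge r}h_g(t)\log\frac{et}r&\text{under \eqref{B}.}\end{cases}
\]
The sufficiency statements of Section \ref{main} derive from the following
estimate.

\begin{theorem}[{\bf Rearrangement estimate}]\label{rearr}
Let $\cL$ be co-canceling, $\alpha\in(0,n)$ and $d\in[n-\alpha,n]$. If $F$
satisfies \eqref{constr} and \eqref{int}, $\mu\in\cF_d$, and $g\ge0$ is a Borel
function, then
\[
\int_{\rn}|I_\alpha F|\,g\,d\mu\le c(\cL,\alpha,d)\int_0^\infty F^*(r)\,\cR g(r)\,dr.
\]
\end{theorem}

We first pass from nonnegative solutions to vector measures. The \emph{defect}
of a measure $G$ on a set $U$ is
\[
\df(G,U)=|G|(U)-|G(U)|=\min_{|a|=1}(|G|-a\cdot G)(U).
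\]
The blow-up to a measure with constant direction, used in the next proof, is
familiar from \cite{DR,St1}. For first-order operators, related bounds on thin
sets are obtained by other means in \cite{DGPR}.

\begin{lemma}\label{thin}
Let $\cA$ be as in Theorem \ref{dimension}, and let $0<\beta<\kappa$. There is
$\ell_0\in(0,\infty]$, with $\ell_0=\infty$ if $\cA=\cL$, such that the following
holds. If $Q\in\cD_j$, $2^{-j}<\ell_0$, and $G$ is a finite measure on $3Q$ with
$\cA G=0$, then there is a Borel set $E\subset Q$ such that, for all $i\ge j$,
\[
|G|(Q\setminus E)\lesssim\df(G,3Q),\qquad
\sum_{Q'\in\cD_i(Q)}|G|(Q'\cap E)^2\lesssim2^{-(i-j)\beta}|G|(3Q)^2.
\]
\end{lemma}

\begin{proof}
Let $S=[0,1)^n$. Apply Theorem \ref{L2}, with an exponent between $\beta$ and
$\kappa$, in finitely many small balls covering $S$. We find an integer $J\ge3$
such that
\begin{equation}\label{limit}
\sum_{S'\in\cD_J(S)}\sigma(\overline{5S'})^2\le\tfrac12\,2^{-J\beta}
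\end{equation}
whenever $\sigma\ge0$, $\sigma(3S)\le1$, and $\cL(a\sigma)=0$ in $3S$ for a unit
vector $a$.

We claim that there are $\delta>0$ and $\ell_0$ such that, if $S\in\cD_i$,
$2^{-i}<\ell_0$ and $\cA G=0$ in $5S$, then
\begin{multline}\label{onestep}
\df(G,3S)\le\delta|G|(5S)\quad\text{implies}\\
\sum_{S'\in\cD_{i+J}(S)}|G|(5S')^2\le2^{-J\beta}|G|(5S)^2.
\end{multline}
Otherwise, rescale a sequence of counterexamples to $S=[0,1)^n$. We obtain
measures $G_\iota$ with $|G_\iota|(5S)=1$ and $\df(G_\iota,3S)\to0$, annihilated
by operators whose coefficients converge to those of $\cL$. For suitable unit
vectors $a_\iota$, the total variation of $G_\iota-a_\iota|G_\iota|$ on $3S$ is
at most $(2\df(G_\iota,3S))^{1/2}$. Along a subsequence, $|G_\iota|\to\sigma$ and
$G_\iota\to a\sigma$ weakly$^*$ in $3S$, and $\cL(a\sigma)=0$. Since
$\limsup|G_\iota|(5S')\le\sigma(\overline{5S'})$, this contradicts \eqref{limit}.

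Now choose a unit vector $a$ such that the nonnegative measure
$\eta=|G|-a\cdot G$ has $\eta(3Q)=\df(G,3Q)$. Put
$C_i(x)=x+(-2^{-i},2^{-i})^n$, and let $E$ be the set of $x\in Q$ such that
\[
\eta(C_i(x))\le\delta|G|(C_i(x))\qquad\text{for all $i\ge j$.}
\]
By the Besicovitch covering theorem, $|G|(Q\setminus E)\lesssim\eta(3Q)$. If
$i>j$ and $S\in\cD_i$ contains a point $x\in E$, then
$3S\subset C_{i-1}(x)\subset5S\subset3Q$, so \eqref{onestep} applies to $S$. Let
$u_i$ be the sum of $|G|(5S)^2$ over the cubes $S\in\cD_i$ that meet $E$. Then
$u_{i+J}\le2^{-J\beta}u_i$ for $i>j$, and $u_i\lesssim|G|(3Q)^2$ for
$j<i\le j+J$. This gives the second estimate.
\end{proof}

We next attach two numbers to each dyadic cube, one built from $F$ and one from
$g\mu$. Let $\theta_j$ be the uniform probability density on
$[-2^{1-j},2^{1-j}]^n$. For $j<i\le\infty$, put
$\Theta_{j,i}=\theta_j*\dots*\theta_{i-1}$, and let $\Theta_{j,j}$ be the Dirac
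mass. The density $\Theta_{j,i}$ is supported in $[-2^{2-j},2^{2-j}]^n$. Moreover,
$\Theta_{j,i}\ge2^{-n}\theta_j$ for $i>j$, since $\Theta_{j+1,i}$ is even in each
variable and is carried by $\supp\theta_j$. Put $F_j=F*\Theta_{j,\infty}$, so that
$F_j=F_i*\Theta_{j,i}$. For $Q\in\cD_j$ and $i>j$, define
\[
\m(Q)=\int_Q|F_j|\,dx\le\int_{9Q}|F|\,dx,\qquad
\delta_i(Q)=\int_Q\big(|F_i|*\Theta_{j,i}-|F_j|\big)dx\ge0.
\]
Let $\Psi$ be the multiple of $(1+|x|)^{-n-1}$ with integral one, and
$\Psi_j=2^{jn}\Psi(2^j\cdot)$. Put
\[
w_j=2^{-j\alpha}\Psi_j*(g\mu),\qquad w(Q)=\fint_Qw_j\,dx\quad\text{for $Q\in\cD_j$.}
\]
Note that $w_j\approx w(Q)$ on $9Q$. Let $U$ be a union of $K$ cubes of $\cD_i$.
Every translate of $U$ has $\mu$-measure $\lesssim K2^{-id}$. Hence, for $j\ge i$,
\begin{equation}\label{weight}
\begin{split}
\sum_{Q\in\cD_j,\,Q\subset U}w(Q)&\lesssim2^{j(n-\alpha)}\int_0^{K2^{-id}}g^*\,ds\\
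&=2^{(j-i)(n-\alpha)}K^{\frac{n-\alpha}d}h_g(K^{n/d}2^{-in}).
\end{split}
\end{equation}

\begin{lemma}\label{discrete}
If $F$ satisfies \eqref{int} and $\mu\in\cF_d$, then
$\int|I_\alpha F|g\,d\mu\lesssim\sum_Q\m(Q)w(Q)$, the sum being over all dyadic
cubes.
\end{lemma}

\begin{proof}
Choose $\zeta\in C_c^\infty(\rn\setminus\{0\})$ with $\sum_j\zeta(2^{-j}\xi)=1$
for $\xi\ne0$, supported where $\widehat\Theta_{0,\infty}\ne0$. Let $\psi$ be the
Schwartz kernel of the multiplier $|\xi|^{-\alpha}\zeta/\widehat\Theta_{0,\infty}$,
and let $\psi_j=2^{jn}\psi(2^j\cdot)$. The Riesz kernel is the sum of the functions
$2^{-j\alpha}\psi_j*\Theta_{j,\infty}$, and the sum of their moduli is
$\lesssim|x|^{\alpha-n}$. Hence $I_\alpha F=\sum_j2^{-j\alpha}\psi_j*F_j$ in
$L^1_{\rm loc}$.

Put $\tau_x(r)=r^{\alpha-n}\int_{B_r(x)}|F|\,dy$. Average the series over
$B_r(x)$, and separate the terms with $2^{-j}\ge r$ from the others. Since
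$|\psi|\lesssim\Psi$, we find
\[
\fint_{B_r(x)}|I_\alpha F|\,dy\lesssim\sum_j2^{-j\alpha}(\Psi_j*|F_j|)(x)
+\sum_{i\ge0}2^{-i}\tau_x(2^ir).
\]
As $F\in L^1_{\rm loc}$, one has $\tau_x(r)\to0$ as $r\to0$ for
$\cH^{n-\alpha}$-a.e.\ $x$ \cite[Section 2.4.3]{EG}, and hence for $\mu$-a.e.\
$x$. At such points $\tau_x$ is bounded, by \eqref{int}, and the last sum tends
to zero. Integration against $g\mu$ gives
$\int|I_\alpha F|g\,d\mu\lesssim\sum_j\int|F_j|w_j\,dx$, as required.
\end{proof}

In the next three lemmas, $S\in\cD_{j_0}$ is a fixed cube, $\cL F=0$ in $17S$,
and $M=\int_{17S}|F|\,dx$. Observe that $\sum_{Q\in\cD_j(S)}\m(Q)\le M$ for
$j\ge j_0$.

\begin{lemma}\label{step}
There are numbers $\epsilon_i\ge0$, $i\ge j_0$, such that
\begin{equation}\label{packing}
\sum_{i\ge j_0}\epsilon_i\le M,\qquad
\sum_{Q\in\cD_j(S)}\delta_i(Q)\le\epsilon_j+\dots+\epsilon_{i-1}
\quad\text{for $j_0\le j<i$.}
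\end{equation}
Moreover, let $0<\beta<\kappa$, $2\le q<\infty$, $Q\in\cD_j(S)$ and $i>j$. Then,
for every function $v\ge0$ on $\cD_i(Q)$,
\begin{equation}\label{key}
\sum_{Q'\in\cD_i(Q)}\m(Q')v(Q')\le c\,2^{-(i-j)\beta/q}\,\m(Q)\|v\|_{\ell^q}
+c\,\delta_i(Q)\|v\|_{\ell^\infty},
\end{equation}
with $c$ independent of $i$ and $j$.
\end{lemma}

\begin{proof}
Let $\Delta_i=|F_{i+1}|*\theta_i-|F_i|\ge0$ and $\epsilon_i=\int_{9S}\Delta_i\,dx$.
The identity
\[
|F_i|*\Theta_{j,i}-|F_j|=\sum_{\iota=j}^{i-1}\Delta_\iota*\Theta_{j,\iota}
\]
gives the second estimate in \eqref{packing}. Put $S_{j_0}=9S$ and
$S_{i+1}=S_i+\supp\theta_i$. Then
$\epsilon_i\le\int_{S_{i+1}}|F_{i+1}|-\int_{S_i}|F_i|$. Also
$\int_{S_i}|F_i|\le M$, because $S_i+\supp\Theta_{i,\infty}\subset17S$. The first
estimate follows by summation.

For $x\in Q$, choose a unit vector $a$ with $a\cdot F_j(x)=|F_j(x)|$. Since
$\Theta_{j,i}(x-\cdot)\gtrsim2^{jn}$ on $3Q$,
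\[
(|F_i|*\Theta_{j,i}-|F_j|)(x)=\big((|F_i|-a\cdot F_i)*\Theta_{j,i}\big)(x)
\gtrsim2^{jn}\df(F_i,3Q).
\]
Thus $\df(F_i,3Q)\lesssim\delta_i(Q)$, and similarly
$\int_{3Q}|F_i|\lesssim\m(Q)+\delta_i(Q)$. The latter bound gives \eqref{key} if
$\delta_i(Q)\ge\m(Q)$. Otherwise, apply Lemma \ref{thin} to $G=F_i\,dx$. The part
of $G$ outside $E$ contributes the last term of \eqref{key}. The numbers
$|G|(Q'\cap E)$ have $\ell^1$ norm $\lesssim\m(Q)$ and $\ell^2$ norm
$\lesssim2^{-(i-j)\beta/2}\m(Q)$. Their $\ell^{q'}$ norm is therefore
$\lesssim2^{-(i-j)\beta/q}\m(Q)$, and H\"older's inequality concludes the proof.
\end{proof}

\begin{lemma}\label{lemA}
Assume \eqref{A}. If $h_g\le1$, then $\sum_{Q\subset S}\m(Q)w(Q)\lesssim M$.
\end{lemma}

\begin{proof}
There are $q\ge2$ and $\beta_0\in[0,\kappa)$ such that
\begin{equation}\label{lq}
\|w\|_{\ell^q(\cD_{j+i}(Q))}\lesssim2^{i\beta_0/q}\qquad\text{for $Q\in\cD_j$,
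$i\ge0$.}
\end{equation}
Indeed, by \eqref{weight} the $K$-th largest value of $w$ on any $\cD_j$ is
$\lesssim K^{\frac{n-\alpha}d-1}$. If $d>n-\alpha$, take $q$ large and
$\beta_0=0$. If $d=n-\alpha<\kappa$, then $w\lesssim1$, and \eqref{weight} with
$K=1$ gives $\|w\|_{\ell^1(\cD_{j+i}(Q))}\lesssim2^{id}$. Take then $q=2$ and
$\beta_0=d$.

Fix $\beta\in(\beta_0,\kappa)$. Choose an integer $J\ge1$ so large that the
number $\vartheta=c2^{-J\beta/q}$, with $c$ from \eqref{key}, satisfies
$\vartheta2^{J\beta_0/q}\le\frac12$. By monotone convergence we may replace $w$
by zero beyond some generation. Define $W$ on the dyadic subcubes of $S$, from
small cubes to large ones, by
\[
W(Q)=w(Q)+\vartheta\|W\|_{\ell^q(\cD_{j+J}(Q))}\qquad\text{for $Q\in\cD_j(S)$,}
\]
with $W=0$ beyond that generation. By Minkowski's inequality and \eqref{lq},
\[
W(Q)\le\sum_{i\ge0}\vartheta^i\|w\|_{\ell^q(\cD_{j+iJ}(Q))}\lesssim1.
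\]
Hence \eqref{key}, with $v=W$, gives
\[
\m(Q)w(Q)\le\m(Q)W(Q)-\sum_{Q'\in\cD_{j+J}(Q)}\m(Q')W(Q')+C\delta_{j+J}(Q).
\]
Sum over all $Q\subset S$. The terms containing $W$ cancel, apart from those of
the first $J$ generations, whose sum is $\lesssim JM$. By \eqref{packing}, the
terms $\delta_{j+J}(Q)$ add up to at most $JM$.
\end{proof}

\begin{lemma}\label{lemB}
Assume \eqref{B}. Let $r>0$, and suppose that $h_g(t)\le1/\log(e+t/r)$ for all
$t>0$. Then
\begin{equation}\label{large}
\sum_{Q\subset S,\ |Q|\ge r}\m(Q)w(Q)\lesssim M.
\end{equation}
Moreover, if $0\le f\le1$ and $\int f\,dx\le r$, then
\begin{equation}\label{small}
\int f\sum_{2^{-jn}<r}w_j\,dx\lesssim r.
\end{equation}
\end{lemma}

\begin{proof}
Let $j_r$ be the largest integer $j$ with $2^{-jn}\ge r$. For $j_0\le j\le j_r$,
\eqref{weight} shows that the $K$-th largest value of $w$ on $\cD_j(S)$ is
$\lesssim(1+j_r-j+\log_2K)^{-1}$. Thus $\cD_j(S)$ splits into families
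$\mathcal E_{j,J}$, where $J$ runs through the powers of $2$ with $J>j_r-j$, such
that $\#\mathcal E_{j,J}\le2^J$ and $w\lesssim1/J$ on $\mathcal E_{j,J}$. Set
$\epsilon_{j_0-1}=M$, and $\epsilon_i=0$ for $i<j_0-1$. Then
\[
\sum_{Q\in\mathcal E_{j,J}}\m(Q)\lesssim2^{-J/2}M+\sum_{i=j-4J}^{j-1}\epsilon_i.
\]
This is trivial if $j-4J<j_0$. Otherwise it follows by summing \eqref{key} over
$\cD_{j-4J}(S)$, with $\beta=\frac12$, $q=2$ and $v=\chi_{\mathcal E_{j,J}}$, and
using \eqref{packing}. Multiply by $1/J$ and sum over $j$ and $J$. Each $J$ occurs
with at most $J$ values of $j$, so the first terms give $\lesssim M$. A given
$\epsilon_i$ occurs only when $i<j\le j_r$ and $5J>j_r-i$, so its coefficient is
at most $10$. This proves \eqref{large}.

As for \eqref{small}, note that $g\le1$ $\mu$-a.e., whence $w_j\lesssim1$. Let
$i=j_r+J$ with $J\ge1$, and put $s=r^{d/n}2^{J\alpha/2}$. Split $g=g'+g''$, with
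$g''=\min\{g,g^*(s)\}$, and split $w_j=w_j'+w_j''$ accordingly. Then
$g''\le h_g(s^{n/d})\lesssim1/J$, so that $\sum_{j_r<j\le i}w_j''\lesssim1$. Also
$\int g'\,d\mu\le s$. Since $2^{-j\alpha}\Psi_j*w_i=2^{-i\alpha}\Psi_i*w_j$,
\[
\int w_iw'_j\,dx=2^{-i\alpha}\int(\Psi_i*w_j)\,g'\,d\mu
\lesssim2^{-i\alpha}s\lesssim r2^{-J\alpha/2}.
\]
Let $W=\sum_{j_r<j\le j_1}w_j$, with $j_1$ arbitrary. From
$W^2\le2\sum_{j_r<i\le j_1}w_i\sum_{j_r<j\le i}w_j$ we get
\[
\int fW^2\,dx\lesssim\int fW\,dx+r\sum_{J\ge1}J2^{-J\alpha/2}.
\]
Since $(\int fW)^2\le r\int fW^2$, it follows that $\int fW\lesssim r$. Now let
$j_1\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rearr}]
We may assume that $F\ne0$, and that $g$ is bounded and $\mu$-integrable. For
each integer $\nu$ with $2^\nu<\|F\|_{L^1}$, define $t_\nu$ by
$\int_0^{t_\nu}F^*=2^\nu$, and put $\lambda_\nu=F^{**}(t_\nu)=2^\nu/t_\nu$. Let
$\cS_\nu$ be the family of maximal dyadic cubes $S$ such that
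\[
\int_{17S}|F|\,dx>c_n\lambda_\nu|S|.
\]
Since $(MF)^*\lesssim F^{**}$, we can choose $c_n$ so that the union $\Omega_\nu$
of the cubes with this property has measure at most $t_\nu$. By maximality,
$\int_{17S}|F|\lesssim\lambda_\nu|S|$ for $S\in\cS_\nu$. Hence
\begin{equation}\label{stop}
\sum_{S\in\cS_\nu}\int_{17S}|F|\,dx\lesssim2^\nu.
\end{equation}
If $F\in L^1$ and $\nu$ is the largest integer above, put $\cS_{\nu+1}=\cD_{j_1}$,
with $j_1$ arbitrary. Then \eqref{stop} holds for this family too.

Let $\cG_\nu$ consist of the dyadic cubes that are contained in a cube of
$\cS_{\nu+1}$, but in no cube of $\cS_\nu$. We have $t_\nu\to0$ as
$\nu\to-\infty$. If $F\notin L^1$, then $\lambda_\nu\to0$ as $\nu\to\infty$, by
\eqref{int}. So every cube with $\m(Q)>0$ belongs to some $\cG_\nu$, once $j_1$
is sufficiently negative. We claim that, uniformly in $j_1$,
\begin{equation}\label{layer}
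\sum_{Q\in\cG_\nu}\m(Q)w(Q)\lesssim2^\nu\,\cR g(t_\nu).
\end{equation}
The right-hand side is at most $2\int_{t_{\nu-1}}^{t_\nu}F^*\,\cR g\,dr$, so the
theorem follows from \eqref{layer} and Lemma \ref{discrete}.

Put $r=t_\nu$, $g_2=\min\{g,g^*(r^{d/n})\}$ and $g_1=g-g_2$. As $w$ is linear in
$g$, we can treat $g_1$ and $g_2$ separately. For $Q\in\cG_\nu\cap\cD_j$ one has
$\m(Q)\lesssim2^\nu\min\{1,2^{-jn}/r\}$. The contribution of $g_1$ to
\eqref{layer} is thus bounded by a multiple of
\[
2^\nu\sum_j\min\{1,2^{-jn}/r\}\,2^{j(n-\alpha)}\int g_1\,d\mu
\lesssim2^\nu r^{-1+\frac\alpha n}\int g_1\,d\mu\le2^\nu h_g(r).
\]
Next, $h_{g_2}(t)\le h_g(\max\{t,r\})$, because $d\ge n-\alpha$. Under \eqref{A},
this gives $h_{g_2}\le\cR g(r)$. Lemma \ref{lemA}, applied to the cubes of
$\cS_{\nu+1}$, and \eqref{stop} then yield \eqref{layer}.

Under \eqref{B}, it gives $h_{g_2}(t)\lesssim\cR g(r)/\log(e+t/r)$. The cubes with
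$|Q|\ge r$ are handled by \eqref{large} and \eqref{stop}. For the others, put
\[
U=\bigcup_{S\in\cS_{\nu+1}}17S,\qquad
f=\lambda_\nu\chi_{\Omega_\nu}+|F|\chi_{U\setminus\Omega_\nu}.
\]
Then $f\lesssim\lambda_\nu$ a.e., and $\int f\lesssim2^\nu=\lambda_\nu r$.
Moreover,
\[
\int_{9Q}|F|\,dx\lesssim\int_{9Q}f\,dx\qquad\text{for $Q\in\cG_\nu$.}
\]
To see this, divide $9Q$ into $9^n$ dyadic cubes of the size of $Q$. If one of
them lies in a cube of $\cS_\nu$, then
$\int_{9Q}f\ge\lambda_\nu|Q|\gtrsim\int_{17Q}|F|$. If not, every $S\in\cS_\nu$
that meets one of them is contained in it, and
$\int_S|F|\lesssim\lambda_\nu|S|=\int_Sf$. Therefore, with $w$ built from $g_2$,
\eqref{small} gives
\[
\sum_{Q\in\cG_\nu,\ |Q|<r}\m(Q)w(Q)\lesssim\int f\sum_{2^{-jn}<r}w_j\,dx
\lesssim2^\nu\,\cR g(r).
\]
This completes the proof of \eqref{layer}.
\end{proof}

\section{Proofs of the main results}\label{proofs}

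\begin{proof}[Proof of Theorem \ref{thmA}]
(i) We use an observation in the spirit of \cite{KP}. The function
$t^{1-\alpha/n}h_g(t)$ is nondecreasing, so $h_g\ge h_g(t)/2$ on an interval of
length greater than $t$. Hence $\cR g\le2(h_g)^*$, and \eqref{hardydual} gives
\begin{equation}\label{Rbound}
\|\cR g\|_{X'(0,\infty)}\le2c_1\|g\|_{Y'(0,\infty)}.
\end{equation}
The choice $g=\chi_{(0,1)}$ shows that $\min\{1,r^{-1+\alpha/n}\}\in X'(0,\infty)$.
Thus every $F\in X(\rn)$ satisfies \eqref{int}. The inequality \eqref{trace} now
follows from Theorem \ref{rearr}, H\"older's inequality and \eqref{dual}.

(ii) The matrix $\cL(\xi)$ has rank less than $m$ over the field of rational
functions. So there is a nonzero homogeneous polynomial map $b:\rn\to\R^m$ with
$\cL(\xi)b(\xi)=0$. Take one of least degree. The homogeneous function
$K=b(\nabla)|x|^{\alpha-n}$ does not vanish identically on $\rn\setminus\{0\}$,
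since otherwise $|\xi|^{-\alpha}b(\xi)$ would be such a polynomial of lower
degree. Hence there are a unit vector $a$ and an open convex cone
$\Gamma\not\ni0$ such that $a\cdot K>0$ on $\Gamma$.

Let $\varphi\ge0$ be a nonzero smooth function with compact support in
$(-\Gamma)\cap\{1<|x|<2\}$, and put $G=b(\nabla)\varphi$. Then $\cL G=0$. On
$\overline\Gamma$, the function $a\cdot I_\alpha G$ is a positive multiple of
$(a\cdot K)*\varphi$. It is therefore positive there, and bounded away from zero
on $\Gamma\cap B_1$.

Let $f\ge0$ be bounded, with compact support in $(0,\infty)$. Denote by $f_j$ its
average over $(2^{jn},2^{(j+1)n})$, and put $F(x)=\sum_jf_jG(2^{-j}x)$. The terms
have disjoint supports, so $\|F\|_{X(\rn)}\lesssim\|f\|_{X(0,\infty)}$. For
$x\in\Gamma$,
\[
a\cdot I_\alpha F(x)\gtrsim\sum_{2^j>|x|}f_j2^{j\alpha}
\gtrsim\int_{(2|x|)^n}^\infty r^{-1+\frac\alpha n}f(r)\,dr.
\]
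Since $\mu(\Gamma\cap B_R)$ is a constant times $R^d$, \eqref{trace} and the
boundedness of dilations give \eqref{hardy} for such $f$. The general case follows
by monotone convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
The condition \eqref{log} is \eqref{Rbound}, up to the constant. Its sufficiency
follows as in the preceding proof. For the converse, note that $\kappa\le d<n$.
By the constant rank, $\ker\cL(\xi)\ne\{0\}$ for all $\xi$. Hence
\eqref{hardydual} holds, by Theorem \ref{thmA}(ii).

\emph{Step 1: flat measures.} Choose a subspace $V$ of dimension $n-\kappa$ and a
unit vector $a$ with $\cL(\xi)a=0$ for $\xi\in V$. Put $\pi=V^\perp$. Let
$\mu\in\cF_d$ be a positive multiple of $\cH^\kappa\llcorner\pi$ if $d=\kappa$,
and of $\operatorname{dist}(x,\pi)^{d-n}dx$ if $d>\kappa$. This measure is
homogeneous of degree $d$ and invariant under translations along $\pi$. Thus
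$\mu(B_R(z))=c'R^d$ for $z\in\pi$.

Fix $\phi\in C^\infty_c(B_2)$ with $\chi_{B_1}\le\phi\le1$, and put
$\sigma=\phi\,\cH^\kappa\llcorner\pi$. For $0<\rho\le1$, let $\eta_\rho$ be a
standard mollifier supported in $B_\rho$. If $z\in\pi$ and $R>0$, then
$\int_{B_R(z)}(\rho+|x-z|)^{-d}d\mu\ge c_R\log\frac e\rho$. It follows that
\begin{equation}\label{plate}
\int_{B_R}I_\alpha(\sigma*\eta_\rho)\,d\mu\ge c'_R\log\frac e\rho.
\end{equation}
This step does not use the constant rank.

\emph{Step 2: a compactly supported solution.} We use a polynomial potential, as
in \cite{Ra}. Let $\varrho\ge1$ be the rank of $\cL(\xi)$ for $\xi\ne0$, and write
$\det(z-\cL(\xi)^T\cL(\xi))=z^{m-\varrho}p(\xi,z)$. Put $q(\xi)=p(\xi,0)$ and
$\mathcal B(\xi)=p(\xi,\cL(\xi)^T\cL(\xi))$. Both are homogeneous polynomials of
degree $2k\varrho$. For $\xi\ne0$, one has $q(\xi)\ne0$, and
$\mathcal B(\xi)/q(\xi)$ is the orthogonal projection onto $\ker\cL(\xi)$.

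Let $K$ be a fundamental solution of the elliptic operator $q|_V(\nabla)$ on $V$,
extended to $\rn$ as a constant along $\pi$. By elliptic regularity,
$K\in W^{2k\varrho-1,p_0}_{\rm loc}$ for some $p_0>1$. Since
$\mathcal B(\xi)a=q(\xi)a$ on $V$, the Leibniz rule gives
\[
G:=\mathcal B(\nabla)(\phi Ka)=a\sigma+E,\qquad E\in L^{p_0}(\rn).
\]
The measure $G$ is supported in $B_2$, has integral zero, and satisfies
$\cL G=0$. Put $G_\rho=G*\eta_\rho$. Then
\begin{equation}\label{errors}
\int_{B_4}I_\alpha|E*\eta_\rho|\,d\mu\lesssim1,\qquad
|I_\alpha G_\rho(y)|\lesssim|y|^{-d-1}\quad\text{for $|y|\ge4$.}
\end{equation}
The second bound holds because $G_\rho$ has integral zero. The first holds because
$I_\alpha(\mu\llcorner B_4)\in L^{p_0'}(B_3)$. Indeed, the function
$x\mapsto\ell^{-d}\mu(B_4\cap B_\ell(x))$ is bounded by $1$ and has integral
$\lesssim\ell^\alpha$, so its $L^{p_0'}$ norms are summable over dyadic $\ell\le8$.

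\emph{Step 3: testing.} Let $g\in Y'(0,\infty)$, and put
$\widetilde g(x)=g^*(|x|^d)$. Then
$\|\widetilde g\|_{Y'(\rn,\mu)}\lesssim\|g\|_{Y'(0,\infty)}$. Fix a unit vector
$\omega\in\pi$. Given $0<r\le t$, put $L=t^{1/n}/9$, $\rho=(r/t)^{1/n}$ and
\[
F_{r,t}(x)=rL^{-n}G_\rho(x/L-5\omega).
\]
This field is smooth, compactly supported and satisfies \eqref{constr}. Also
$\|F_{r,t}\|_{L^\infty}\lesssim1$ and $\|F_{r,t}\|_{L^1}\lesssim r$. By the
invariances of $\mu$,
\[
\int a\cdot I_\alpha F_{r,t}\,\widetilde g\,d\mu
=r\int a\cdot I_\alpha G_\rho(y)\,g^*(L^d|y+5\omega|^d)\,d\mu(y).
\]
On $B_4$ the last factor lies between $g^*(t^{d/n})$ and $g^*(L^d)$. By
\eqref{errors}, the integral outside $B_4$ has modulus $\lesssim g^{**}(L^d)$. As
$g^{**}(L^d)\lesssim h_g(t)\le h_g(r)$, we infer from \eqref{plate} and
\eqref{errors} that
\begin{equation}\label{test}
r\,g^*(t^{d/n})\log\frac{et}r\le C\int a\cdot I_\alpha F_{r,t}\,\widetilde g\,d\mu
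+Cr\,h_g(r).
\end{equation}

Let $f=\sum_ib_i\chi_{(0,r_i)}$ be a finite sum with $b_i>0$. For arbitrary
$t_i\ge r_i$, the field $F=\sum_ib_iF_{r_i,t_i}$ satisfies
$F^{**}(s)\lesssim\sum_ib_i\min\{1,r_i/s\}=f^{**}(s)$. Hence
$\|F\|_X\lesssim\|f\|_X$. Sum the inequalities \eqref{test}, apply \eqref{trace}
and \eqref{hardydual}, and take the supremum over the $t_i$. With
$\cR_0g(r)=\sup_{t\ge r}g^*(t^{d/n})\log\frac{et}r$, we obtain
\begin{equation}\label{sum}
\sum_ib_ir_i\big(\cR_0g(r_i)+h_g(r_i)\big)\lesssim c_2\|f\|_X\|g\|_{Y'}.
\end{equation}
For $s\ge s_0=r^{d/n}$,
\[
g^{**}(s)\le\frac{s_0}s\,h_g(r)
+\frac{\cR_0g(r)}s\int_{s_0}^s\frac{d\tau}{\log(e\tau/s_0)},
\]
and therefore $\cR g\lesssim h_g+\cR_0g$. Moreover, $r^{d/n}\cR g(r)$ is
nondecreasing, since $t^{d/n}h_g(t)$ is. As $d<n$, this gives
$\int_0^r\cR g\lesssim r\,\cR g(r)$. Thus \eqref{sum} yields
$\int f\,\cR g\lesssim c_2\|f\|_X\|g\|_{Y'}$. Since $\cR g$ is nonincreasing,
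these functions $f$ suffice to compute its norm in $X'$, and \eqref{log} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corL1}]
Let $d=n-\alpha$ and $X=Y=L^1$. Then \eqref{hardy} holds, whereas \eqref{log}
fails for $g=1$. Hence (i) implies (iii) by Theorem \ref{thmA}, and the converse
holds for constant rank operators by Theorem \ref{thmB}.

Assume (i), and let $F$ and $\mu$ be as in (ii). Take $g=\chi_{B_1}$, so that
$h_g\le1$. Fix $j_0$ such that $17S\subset B_2$ for every $S\in\cD_{j_0}$ that
meets $B_{3/2}$. By Lemma \ref{lemA}, the subcubes of these cubes contribute
$\lesssim\|F\|_{L^1}$ to the sum in Lemma \ref{discrete}. For the remaining cubes
$Q\in\cD_j$, one has $w(Q)\lesssim2^{-j(\alpha+1)}$ if $j\ge j_0$, and
$w(Q)\lesssim2^{j(n-\alpha)}$ if $j<j_0$. Since
$\sum_{Q\in\cD_j}\m(Q)\le\|F\|_{L^1}$, (ii) follows.

If (i) fails, take $a$, $\sigma$ and $\mu$ from Step 1 of the preceding proof. For
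$\rho<\frac12$, the fields $a\,\sigma*\eta_\rho$ are bounded in $L^1$ and are
annihilated by $\cL$ in $B_{1/2}$. By \eqref{plate} with $R=\frac14$, their
dilates violate (ii) as $\rho\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dimension}]
We may assume that $\kappa\ge1$ and that $Z$ is compact. Choose
$0<s<\beta<\kappa$ with $\cH^s(Z)=0$. Let $j$ be large, let $Q\in\cD_j$ meet $Z$,
and let $E$ be given by Lemma \ref{thin}. For every $i_0\ge j$, the set $Z$ can be
covered by dyadic cubes of generations $i\ge i_0$, with at most $2^{is}$ cubes of
generation $i$. By the Cauchy--Schwarz inequality,
\[
|G|(Z\cap E)\lesssim\sum_{i\ge i_0}2^{is/2}\,2^{-(i-j)\beta/2}\,|G|(3Q).
\]
Letting $i_0\to\infty$ gives $|G|(Z\cap E)=0$. Consequently,
\begin{equation}\label{last}
|G|(Z)\lesssim\sum_{Q\in\cD_j,\ Q\cap Z\ne\emptyset}\df(G,3Q).
\end{equation}
Write $G=u|G|$, and let $U$ be a compact neighborhood of $Z$ in $\Omega$. Let
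$b:\rn\to\R^m$ be continuous, with $|b|\le1$. If $x_Q$ is the center of $Q$, then
\[
\df(G,3Q)\le\int_{3Q}(1-b(x_Q)\cdot u)\,d|G|\le\int_{3Q}|u-b(x_Q)|\,d|G|.
\]
Letting $j\to\infty$ in \eqref{last}, we get $|G|(Z)\lesssim\int_U|u-b|\,d|G|$.
The right-hand side can be made arbitrarily small by the choice of $b$.
\end{proof}

\end{document}
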